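# Entropy decay for conservative interacting systems on arbitrary graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Poincaré and logarithmic Sobolev inequalities for Kawasaki dynamics with bounded local interactions, when the particles move on an arbitrary weighted graph. Suppose that a free particle has spectral gap $\lambda$ and that the Gibbs measure is spectrally independent. Then the system of $N\le n/2$ particles on $n$ sites has a spectral gap of order $\lambda$, and a logarithmic Sobolev constant at least of order $\lambda/\log(n/N)$. At positive density, both bounds are sharp on every graph. On the complete graph we obtain a modified logarithmic Sobolev inequality that is uniform in $n$ and $N$. The method represents the Gibbs measure as a mixture of Bernoulli–Laplace models. It covers ferromagnetic Ising models with bounded susceptibility, the tree uniqueness regime, and random regular graphs in a range extending beyond uniqueness.

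## 1. Introduction

Two mechanisms govern the relaxation of a particle system with a conservation law. The interaction determines whether distant parts of the system decorrelate, and the geometry determines how quickly mass travels between them. One expects that, away from phase transitions, the first costs only a constant factor, while the second is already visible for a single free particle. We prove a general statement of this kind.

### 1.1. Conservative dynamics

Fathi and Maas [FM16], building on [BCDP06, CDP09], developed a Bochner method for bounding the entropic Ricci curvature of [EM12]. A positive bound yields a modified logarithmic Sobolev inequality, a Poincaré inequality and a transport inequality. In their conservative examples any two sites can exchange particles, and the equilibrium is a conditioned product measure. It is natural to ask for the same inequalities without either feature. Curvature bounds cannot be expected in that generality: with inhomogeneous rates, the entropy may fail to be convex in time even on the complete graph [CDP09, Section 4.2].

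For boxes in $\mathbb Z^D$, the sharp inequalities hold under strong mixing conditions, by work of Lu and Yau [LuY93], Yau [Yau96], and Cancrini, Martinelli and Roberto [CMR02]. Their multiscale arguments use the lattice structure. For non-conservative dynamics this restriction was removed by Chen, Liu and Vigoda [CLV21]. They showed that the spectral independence condition of [ALO20] gives optimal mixing on all graphs of bounded degree.

The conservative theory on general graphs is less complete. For dynamics that exchange arbitrary pairs of sites, [JMPV23] treats independent sets of fixed size, and [KPPY24] proves rapid mixing for the ferromagnetic Ising model in the tree uniqueness regime. Both use zero-free regions of the partition function. Bauerschmidt, Bodineau and Dagallier [BBD25] give a spectral condition for such dynamics. They deduce bounds, with polylogarithmic losses, for nearest-neighbour exchanges on random regular graphs. For the exclusion process, which has no interaction, the spectral gap equals that of one particle on every graph [CLR10].

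Our main result, Theorem 2.4, is a conservative counterpart of the theorem of [CLV21]. Under spectral independence, and for any weighted graph of allowed exchanges, it gives
$$
\operatorname{gap}\asymp\lambda,\qquad \operatorname{Ent}(f^2)\le \frac{C\log(n/N)}{\lambda}\,\mathcal E(f,f).
$$
To our knowledge these bounds are new even for the high-temperature Ising model on a general graph of bounded degree.

### 1.2. The mixture approach

We reveal part of the configuration until the remaining particles are uniformly distributed on the remaining sites. The conditional law is then the equilibrium of a Bernoulli–Laplace model. The proof has three parts.

First, the chemical potential can be chosen freely in the canonical ensemble. A large value makes the Gibbs weight a positive combination of indicators $\mathbf 1\{S\subset\eta\}$. Combined with electrical network reduction, this compares any graph of exchanges with the complete graph, at every temperature.

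Second, at low density we remove the interaction by revealing local patterns at random times, and we show that a fixed fraction of the entropy survives.

Third, we reach low density by revealing particles one at a time. This requires Gaussian concentration of linear statistics in the canonical ensemble. We derive it from spectral independence of the grand canonical ensemble, without complex analysis.

Tracking the entropy along a process of revelations is the idea behind the martingale method [LuY93] and localization schemes [CE22]; see also [CLV21, AJKPV22]. Our random patterns are in the spirit of the Edwards–Sokal coupling. Comparing ensembles through a local limit theorem is classical.

### 1.3. Organization and notation

Section 2 introduces the model and states the main theorem. Section 3 develops the method and proves a general criterion. Section 4 treats examples, and the Appendix contains two lemmas on networks.

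We write $\nu[f]$ for expectations and $\operatorname{Ent}_\nu f=\nu[f\log f]-\nu[f]\log\nu[f]$. Sums $\sum_{xy}$ run over unordered pairs of distinct sites. We set $\varphi(u)=u\log u-u+1$, so that $0\le\varphi(u)\le(u-1)^2$. We often use the entropy inequality
$$
\nu[fG]\le \operatorname{Ent}_\nu f+\log\nu[e^G],\qquad f\ge0,\quad \nu[f]=1. \tag{1.1}
$$
Constants $C$ may change from line to line. They never depend on the number of sites, the number of particles, or the graph of exchanges.

## 2. Lattice gases and functional inequalities

### 2.1. The model

Let $V$ be a set of $n\ge2$ sites. A configuration is a subset $\eta\subset V$, identified with its indicator vector $(\eta_x)$. Exchanging the contents of $x$ and $y$ gives $\eta^{xy}$, and $\nabla_{xy}f(\eta)=f(\eta^{xy})-f(\eta)$.

**Definition 2.1.** For $b>0$ and an integer $\Delta\ge1$, the class $\mathcal G(b,\Delta)$ consists of the potentials
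$$
H(\eta)=\sum_i\Phi_i(\eta\cap A_i)
$$
such that $|\Phi_i|\le b$, $1\le|A_i|\le\Delta$, and each site belongs to at most $\Delta$ of the sets $A_i$. Two sites *interact* if they lie in a common $A_i$.

Each site interacts with fewer than $\Delta^2$ others, and adding a particle changes $H$ by at most $B:=2b\Delta$. The canonical and grand canonical measures are
$$
\mu_N(\eta)\propto e^{H(\eta)}\mathbf 1\{|\eta|=N\},\qquad \mu^z(\eta)\propto e^{H(\eta)+z|\eta|}\quad(z\in\mathbb R).
$$
A *pinning* of a measure is its conditional law given the configuration on some subset of sites, possibly empty. The other sites are called *free*. A pinning of a canonical measure is again canonical, with a potential in $\mathcal G(b,\Delta)$ on the free sites.

Let $\nu$ be canonical with $k<m$ particles on $m$ sites. The probabilities $\nu(x\in\eta,\,y\notin\eta)$ and $\nu(x\notin\eta,\,y\in\eta)$ differ by a factor of at most $e^{2B}$. Summing over $y$ gives
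$$
e^{-2B}\frac{k}{m-k}\le\frac{\nu(x\in\eta)}{\nu(x\notin\eta)}\le e^{2B}\frac{k}{m-k}. \tag{2.1}
$$
By successive pinning, if $k\le m/2$, then
$$
\nu(T\subset\eta)\le (2e^{2B}k/m)^{|T|}\quad\text{for every set }T. \tag{2.2}
$$

The particles move according to conductances $c_{xy}=c_{yx}\ge0$ that form a connected graph. This graph need not be related to the interaction, and its degrees need not be bounded. The spectral gap $\lambda$ of a free particle is the largest constant such that
$$
\sum_{xy}c_{xy}(g(x)-g(y))^2\ge\lambda\min_{a\in\mathbb R}\sum_x(g(x)-a)^2\quad\text{for all }g:V\to\mathbb R.
$$
The Kawasaki dynamics has generator
$$
\mathcal Lf(\eta)=\sum_{xy}c_{xy}\min\{1,e^{H(\eta^{xy})-H(\eta)}\}\,\nabla_{xy}f(\eta).
$$
It is reversible for $\mu_N$, with Dirichlet form $\mathcal E(f,g)=-\mu_N[f\mathcal Lg]$. Put
$$
\mathcal D_c(f,g)=\sum_{xy}c_{xy}\,\mu_N[\nabla_{xy}f\,\nabla_{xy}g].
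$$
For $g=f$ or $g=\log f$ we have $\frac12e^{-2B}\mathcal D_c\le\mathcal E\le\frac12\mathcal D_c$. Any other reversible rates comparable to $c_{xy}$ would serve equally well. We write $\mathcal D_*$ for the form with $c_{xy}\equiv1/n$, for which $\lambda=1$.

### 2.2. The Bernoulli–Laplace model

The case $H=0$, $c\equiv1/n$ is our starting point.

**Proposition 2.2.** *Let $H=0$ and $1\le N\le n/2$. With a universal constant $C$,*
$$
\operatorname{Ent}_{\mu_N}f\le C\,\mathcal D_*(f,\log f),\qquad
\operatorname{Ent}_{\mu_N}(f^2)\le C\log(n/N)\,\mathcal D_*(f,f). \tag{2.3}
$$

The first inequality, for $f>0$, follows from the Ricci curvature bound $1/2$ of [EMT15, FM16]. The second is due to Lee and Yau [LeY98, Theorem 5].

### 2.3. Spectral independence

**Definition 2.3** ([ALO20])**.** A measure on $\{0,1\}^V$ is *$\chi$-spectrally independent* if each of its pinnings $\nu$ satisfies
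$$
\operatorname{Var}_\nu\Big(\sum_xv_x\eta_x\Big)\le\chi\sum_xv_x^2\operatorname{Var}_\nu(\eta_x)\quad\text{for all }v\in\mathbb R^V.
$$

**Theorem 2.4.** *Let $H\in\mathcal G(b,\Delta)$ and $1\le N\le n/2$. Assume one of the following:*

*(a) $\mu^z$ is $\chi$-spectrally independent for every $z\in\mathbb R$;*

*(b) $\mu_N$ is $\chi$-spectrally independent.*

*Then there is $C=C(b,\Delta,\chi)$ such that, for all connected conductances $c$:*

*(i) the spectral gap of $\mathcal L$ lies between $\lambda/C$ and $C\lambda$;*

*(ii) $\operatorname{Ent}_{\mu_N}(f^2)\le C\lambda^{-1}\log(n/N)\,\mathcal E(f,f)$ for all $f$;*

*(iii) if $c\equiv1/n$, then $\operatorname{Ent}_{\mu_N}f\le C\,\mathcal E(f,\log f)$ for all $f>0$.*

The case $N>n/2$ follows by exchanging particles and holes.

**Remark 2.5.** Since $\mathcal E(f,\log f)\ge4\mathcal E(\sqrt f,\sqrt f)$, part (ii) implies exponential decay of the entropy at a rate $\alpha\ge\lambda/(C\log(n/N))$. As $\log(1/\min\mu_N)\le Cn$, Pinsker's inequality bounds the mixing time by $C\alpha^{-1}\log n$. At fixed density this is $O(\lambda^{-1}\log n)$. On the complete graph, (iii) gives $O(\log n)$ for every $N$.

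By [EM12, Theorem 7.5], the transport inequality for the discrete transport metric $\mathcal W$ follows as well. At fixed density we thus obtain the three inequalities that a Ricci bound of order $\lambda$ would imply. We do not prove such a Ricci bound.

**Remark 2.6.** At fixed density, (ii) has the optimal order on every graph, by the upper bound in (i). For general $N$, testing with the indicator of the least likely configuration shows that the constant in (ii) is at least $\log(n/N)/\max_x\sum_yc_{xy}$. Hence (ii) is also optimal for every $N$ on complete graphs and on expanders. On boxes at vanishing density, [CMR02] gives a better bound.

**Remark 2.7.** Condition (b) is necessary if (iii) is to hold uniformly over all pinnings of $\mu_N$. Indeed, (iii) implies a Poincaré inequality. Applying it to linear functions and using (2.1) gives Definition 2.3.

## 3. The mixture method

Unless stated otherwise, constants in this section depend only on $b$ and $\Delta$.

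### 3.1. Removing the geometry

The first result needs no assumption on correlations.

**Theorem 3.1.** *Let $H\in\mathcal G(b,\Delta)$ and $1\le N\le n/2$. For all connected conductances and all $f$,*
$$
\lambda\,\mathcal D_*(f,f)\le C\,\mathcal D_c(f,f).
$$
*Moreover, the spectral gap of $\mathcal L$ is at most $C\lambda$.*

We use the following representation of the Gibbs weight.

**Lemma 3.2.** *Let $e^z=2^\Delta e^{4b}$ and $W(\eta)=e^{H(\eta)-H(\emptyset)+z\Delta|\eta|}$. There are numbers $w(S)\ge0$ such that*
$$
W(\eta)=\sum_{S\subset\eta}w(S)\quad\text{for every }\eta\subset V.
$$
*Furthermore, $W(\eta\cup\{y\})\le\Lambda W(\eta)$, where $\Lambda=e^{B+z\Delta}$.*

*Proof.* For $a\subset A_i$ put $W_i(a)=e^{\Phi_i(a)-\Phi_i(\emptyset)+z|a|}$. By Möbius inversion, $W_i(a)=\sum_{T\subset a}w_i(T)$, where $w_i(\emptyset)=1$ and, for $T\ne\emptyset$,
$$
w_i(T)=\sum_{a\subset T}(-1)^{|T\setminus a|}W_i(a)\ge e^{z|T|-2b}-2^\Delta e^{z(|T|-1)+2b}=0 .
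$$
Let $d_x\le\Delta$ be the number of sets $A_i$ containing $x$. Then $W$ is the product of the factors $W_i(\eta\cap A_i)$ and $1+(e^{z(\Delta-d_x)}-1)\eta_x$. Nonnegative combinations of the functions $\mathbf 1\{S\subset\eta\}$ are closed under products, which proves the representation. The last assertion follows from the definition of $B$. ∎

*Proof of Theorem 3.1.* Put $Z=\sum_{|\eta|=N}W(\eta)$, so that $\mu_N=W/Z$ on configurations of size $N$. For $|S|\le N$ and conductances $a$ on $V\setminus S$, set
$$
T_S(a)=\sum_{\eta\supset S,\,|\eta|=N}\ \sum_{xy\subset V\setminus S}a_{xy}(\nabla_{xy}f(\eta))^2 .
$$
This vanishes if $|S|=N$. For $|S|<N$, let $c^S$ be the reduced network of Lemma A.1, whose gap is at least $\lambda$. Lemma A.2, applied on $V\setminus S$, gives
$$
\lambda\,T_S(1/n)\le5\,T_S(c^S). \tag{3.1}
$$
We multiply by $w(S)$ and sum over $S$.

If $\nabla_{xy}f(\eta)\ne0$, exactly one of $x,y$ belongs to $\eta$. Therefore
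$$
\sum_Sw(S)T_S(1/n)=\frac1n\sum_{|\eta|=N}\sum_{xy}W(\eta\setminus\{x,y\})(\nabla_{xy}f(\eta))^2\ge\frac Z\Lambda\,\mathcal D_*(f,f). \tag{3.2}
$$

For the right-hand side of (3.1), we follow the motion of a single hole. For $|\zeta|=N+1$ and $x\in\zeta$, put $g_\zeta(x)=f(\zeta\setminus\{x\})$. Substituting $\zeta=\eta\cup\{x,y\}$ and using Lemma A.1, we get
$$
T_S(c^S)=2\sum_{\zeta\supset S}\sum_{xy\subset\zeta\setminus S}c^S_{xy}(g_\zeta(x)-g_\zeta(y))^2
\le2\sum_{\zeta\supset S}\sum_{xy\subset\zeta}c_{xy}(g_\zeta(x)-g_\zeta(y))^2 .
$$
Now $\sum_{S\subset\zeta}w(S)=W(\zeta)$ and $2W(\zeta)\le\Lambda\big(W(\zeta\setminus\{x\})+W(\zeta\setminus\{y\})\big)$. It follows that
$$
\sum_Sw(S)T_S(c^S)\le\Lambda Z\,\mathcal D_c(f,f).
$$
This proves the comparison with $C=5\Lambda^2$.

For the upper bound on the gap, take $f(\eta)=\sum_xg(x)\eta_x$, where $g$ is a mean-zero eigenfunction of the free particle with eigenvalue $\lambda$. Under the uniform measure $\pi$ on the subsets of a given size of a set $F$, a linear function satisfies
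$$
\operatorname{Var}_\pi f=\frac1{2|F|}\sum_{xy\subset F}\pi[(\nabla_{xy}f)^2].
$$
The weights $w(S)\mathbf 1\{S\subset\eta\}/Z$ define a joint law of $(S,\eta)$. Under it, $\eta$ has law $\mu_N$, and given $S$ it is uniform among the $N$-sets containing $S$. Conditioning on $S$ and using (3.2) gives $\operatorname{Var}_{\mu_N}f\ge\mathcal D_*(f,f)/(2\Lambda)$.

By (2.1), $\mu_N(\eta_x\ne\eta_y)$ lies between $N/(Cn)$ and $CN/n$. Hence
$$
\operatorname{Var}_{\mu_N}f\ge\frac{N}{Cn}\sum_xg(x)^2,\qquad \mathcal E(f,f)\le\frac{CN\lambda}{n}\sum_xg(x)^2 ,
$$
and the gap is at most $C\lambda$. ∎

### 3.2. Removing the interaction at low density

Throughout this subsection, $\nu$ is a canonical measure with potential $H\in\mathcal G(b,\Delta)$ and $k\ge1$ particles on $m$ sites. We write $p=k/m$.

**Lemma 3.3.** *If $p\le(8\Delta^2e^{2B})^{-1}$, then every function $G$ defined on all configurations satisfies*
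$$
\operatorname{Var}_\nu G\le2\,\nu\Big[\sum_{x\in\eta}\big(G(\eta)-G(\eta\setminus\{x\})\big)^2\Big].
$$

*Proof.* Consider the reversible chain that removes a uniformly chosen particle, leaving a set $T$, and reinserts it at $y\notin T$ with probability $\kappa_T(y)\propto e^{H(T\cup\{y\})-H(T)}$. We use path coupling for the distance $|\eta\setminus\eta'|$.

Let $\eta,\eta'$ differ only in the position of one particle, at $u$ and $u'$ respectively. With probability $1/k$ we remove this particle from both configurations, and they coalesce. Otherwise we remove the same common particle from both.

In the second case, the two unnormalized reinsertion weights agree except at $u$, $u'$ and the sites interacting with them. There are at most $2\Delta^2$ such sites. Each weight is at most $e^B$, and each total is at least $e^{-B}m/2$. So the reinsertions can be coupled to agree except with probability $4\Delta^2e^{2B}/m\le1/(2k)$. The distance remains $1$ if they agree, and is at most $2$ otherwise.

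The expected distance after one step is thus at most $1-1/(2k)$. The spectral gap is therefore at least $1/(2k)$ [LP17, Theorems 13.1 and 14.6], that is,
$$
\operatorname{Var}_\nu G\le 2\,\nu\Big[\sum_{x\in\eta}\operatorname{Var}_{\kappa_{\eta\setminus\{x\}}}G\big((\eta\setminus\{x\})\cup\{\cdot\}\big)\Big].
$$
Finally, bound each conditional variance by the mean square deviation from $G(\eta\setminus\{x\})$. ∎

A *block* is one of the sets $A_i$ or a singleton, with repetitions allowed. Each site lies in at most $\Delta+1$ blocks. A *pattern* is a pair $E=(A,a)$, where $A$ is a block and $a\subset A$. We identify it with the event $\{\eta\cap A=a\}$. Patterns of probability zero are omitted from all sums.

**Lemma 3.4.** *There is $\delta_2\in(0,1/2]$ such that, if $p\le\delta_2$, $f>0$ and $\nu[f]=1$, then*
$$
\sum_E\nu(E)\,\varphi(\nu[f\mid E])\le C\operatorname{Ent}_\nu f .
$$

*Proof.* We first show that, for small $\delta_2$,
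$$
\nu(E)\ge p^{|a|}/C\quad\text{for every pattern }E=(A,a)\text{ of positive probability}. \tag{3.3}
$$
Pin the particles of $a$ one after another. By (2.1), the $j$th site has conditional odds of being occupied at least $e^{-2B}(k-j+1)/m\ge e^{-2B}p/\Delta$. Then pin the holes of $A\setminus a$. Each of these sites has conditional odds of being occupied at most $e^{2B}k/(m-k-\Delta)$. This is at most $1$ for small $\delta_2$, since $m\ge1/\delta_2$. This proves (3.3).

Write $u_E=\nu[f\mid E]$. We treat large and bounded values of $u_E$ separately.

*Large values.* Split the patterns into a number of classes depending only on $\Delta$, so that the blocks within each class are pairwise disjoint. By (2.2) and (3.3), there is $C_1\ge1$ such that
$$
\nu\Big(\bigcap_{E\in\mathcal J}E\Big)\le\prod_{E\in\mathcal J}C_1\nu(E)
$$
for every subfamily $\mathcal J$ of a class. Put $M=e^{2C_1}$. Let $\mathcal C$ be the set of patterns in a given class with $u_E\ge M$, and let $G=\sum_{E\in\mathcal C}\mathbf 1_E\log u_E$. Expanding the product gives
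$$
\nu[e^G]\le\nu\Big[\prod_{E\in\mathcal C}(1+u_E\mathbf 1_E)\Big]\le\exp\Big(C_1\sum_{E\in\mathcal C}\nu(E)u_E\Big).
$$
Since $C_1\le\frac12\log u_E$ on $\mathcal C$, inequality (1.1) yields
$$
\sum_{E\in\mathcal C}\nu(E)u_E\log u_E\le2\operatorname{Ent}_\nu f.
$$
As $\varphi(u)\le u\log u$ for $u\ge1$, summing over the classes handles all $u_E\ge M$.

*Bounded values.* Now put
$$
G=\sum_{u_E<M}(u_E-1)\mathbf 1_E,\qquad X=\sum_{u_E<M}\nu(E)(u_E-1)^2=\nu[fG]-\nu[G].
$$
For $0\le s\le1/M$, the measure $\nu_s\propto e^{sG}\nu$ is canonical with potential in $\mathcal G(b+1,\Delta+1)$. We choose $\delta_2$ so that Lemma 3.3 applies to this class.

The difference $G(\eta)-G(\eta\setminus\{x\})$ is a sum of at most $2(\Delta+1)$ terms $\pm(u_E-1)$. Each comes from a pattern $(A,a)$ with $x\in A$ and $a\subset\eta$. Lemma 3.3, (2.2) for $\nu_s$, and (3.3) therefore give
$$
\operatorname{Var}_{\nu_s}G\le4\Delta(\Delta+1)\sum_{u_E<M}(u_E-1)^2\,\nu_s(a\subset\eta)\le C_2X .
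$$
The left-hand side is the second derivative of $s\mapsto\log\nu[e^{sG}]$. Hence $\log\nu[e^{s(G-\nu[G])}]\le C_2s^2X/2$, and (1.1) gives
$$
sX\le\operatorname{Ent}_\nu f+C_2s^2X/2.
$$
Take $s=\min\{1/M,1/C_2\}$ and use $\varphi(u)\le(u-1)^2$. ∎

**Proposition 3.5.** *There is $\delta_1>0$ such that, if $p\le\delta_1$, then $\nu$ satisfies both inequalities (2.3), with $(n,N)=(m,k)$ and $C=C(b,\Delta)$.*

*Proof.* Take $\delta_1=\min\{\delta_2/2,\,1/(2\Delta(\Delta+1))\}$. We assign a rate $r_E\in[0,2b(\Delta+1)]$ to each pattern. Patterns with $a=\emptyset$ have rate zero. For the others, set
$$
r_{(A_i,a)}=\Phi_i(a)-\Phi_i(\emptyset)+2b|a|,\qquad r_{(\{x\},\{x\})}=2b(\Delta-d_x),
$$
where the second formula refers to the added singleton blocks and $d_x$ is as in Lemma 3.2. Then
$$
\sum_Er_E\mathbf 1_E(\eta)=H(\eta)-H(\emptyset)+2b\Delta|\eta|, \tag{3.4}
$$
and the last term is constant under $\nu$.

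Sample $\eta$ from $\nu$. Attach an independent exponential clock of rate $r_E$ to each pattern that $\eta$ satisfies. Let $R_t$ be the set of patterns whose clocks have rung by time $t\in[0,1]$. Then
$$
\mathbb P(R_t=R\mid\eta)=\prod_{E\in R}(1-e^{-tr_E})\mathbf 1_E(\eta)\prod_{E\notin R}e^{-tr_E\mathbf 1_E(\eta)} .
$$
By (3.4), the conditional law $\nu_t$ of $\eta$ given $R_t$ is the canonical measure with potential $(1-t)H$, pinned on the blocks in $R_t$. The same holds given the whole history up to time $t$. In particular, $\nu_1$ is uniform on its support.

Let $F_t$ be the set of free sites, and $k_t$ the number of particles in it. Only blocks containing a particle can ring, so
$$
|F_t|\ge m-\Delta(\Delta+1)k\ge m/2,\qquad k_t\le\delta_2|F_t|.
$$

Fix $f>0$ and let $Y_t=\nu_t[f]$. At rate $r_E\nu_t(E)$ this process jumps to $\nu_t[f\mid E]$. Between jumps, its derivative is
$$
-\operatorname{Cov}_{\nu_t}(f,H)=-\sum_Er_E\nu_t(E)\big(\nu_t[f\mid E]-Y_t\big).
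$$
Since $\mathbb E\operatorname{Ent}_{\nu_t}f=\nu[f\log f]-\mathbb E[Y_t\log Y_t]$, we obtain
$$
\frac{d}{dt}\,\mathbb E\operatorname{Ent}_{\nu_t}f=-\mathbb E\sum_Er_E\,\nu_t(E)\,Y_t\,\varphi\Big(\frac{\nu_t[f\mid E]}{Y_t}\Big)\ge-C\,\mathbb E\operatorname{Ent}_{\nu_t}f .
$$
Here we applied Lemma 3.4 to $\nu_t$ and $f/Y_t$, using the traces of the blocks on $F_t$. If $k_t=0$, the measure $\nu_t$ is a point mass and contributes nothing. By Gronwall's lemma,
$$
\operatorname{Ent}_\nu f\le C\,\mathbb E\operatorname{Ent}_{\nu_1}f, \tag{3.5}
$$
and this extends to $f\ge0$ by continuity.

We apply Proposition 2.2 to $\nu_1$ on $F_1$. We have $|F_1|\ge m/2$, $\mathbb E\nu_1=\nu$ and $\nabla_{xy}f\,\nabla_{xy}\log f\ge0$. The first inequality in (2.3) therefore follows by averaging.

For the second, put $\ell_t=\log(m/\max\{k_t,1\})$. We obtain
$$
\operatorname{Ent}_\nu(f^2)\le\frac Cm\sum_{xy}\nu\big[(\nabla_{xy}f)^2\,\mathbb E(\ell_1\mid\eta)\big].
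$$
Given $\eta$, the number $k_t$ decreases at rate at most $Ck_t$, and by at most $\Delta$ at a time. Each decrease raises $\ell_t$ by at most $\Delta(\Delta+1)/k_t$. Hence $\mathbb E(\ell_1\mid\eta)\le\log(m/k)+C\le C\log(m/k)$. ∎

### 3.3. A general criterion

We call a measure $\nu$ on configurations *$K$-subgaussian* if
$$
\log\nu\big[e^{\langle v,\eta-\nu[\eta]\rangle}\big]\le K|v|^2/2\quad\text{for all vectors }v.
$$

**Theorem 3.6.** *There is $\delta_0=\delta_0(b,\Delta)>0$ with the following property. Let $H\in\mathcal G(b,\Delta)$ and $1\le N\le n/2$. Assume that $\mu_N(\,\cdot\mid S\subset\eta)$ is $K$-subgaussian whenever $|S|\le N-\delta_0n$. Then conclusions (i)–(iii) of Theorem 2.4 hold with $C=C(b,\Delta,K)$.*

For $N<\delta_0n$ the assumption is empty, so the conclusions hold at low density for every temperature.

*Proof.* Put $\delta_0=\delta_1/2$, and allow constants to depend on $K$. It suffices to prove (2.3) for $\mu_N$. Indeed, the first inequality in (2.3) is (iii), and its linearization gives $\operatorname{Var}_{\mu_N}f\le C\mathcal D_*(f,f)$. Theorem 3.1 then yields (i) and (ii).

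If $n$ is bounded by a constant, $\mu_N$ is comparable to the uniform measure. Then (2.3) follows from Proposition 2.2 by the Holley–Stroock perturbation argument. We may thus assume that $n$ is large.

Let $k_0=\min\{N,\lfloor\delta_0n\rfloor\}$. Sample $\eta$ from $\mu_N$, and reveal its particles in uniformly random order until $k_0$ remain. Once a set $S$ has been revealed, the conditional law is $\nu=\mu_N(\,\cdot\mid S\subset\eta)$.

Consider a step at which $k>k_0$ particles remain, so that $k>\delta_0n$. The next particle is found at $x\notin S$ with probability $\nu[\eta_x]/k$. If $\nu[f]=1$, the expected loss of entropy in this step equals
$$
\frac1k\sum_{x\notin S}\nu[\eta_x]\,\varphi\Big(\frac{\nu[f\eta_x]}{\nu[\eta_x]}\Big)\le\frac1k\sum_{x\notin S}\frac{(\nu[f\eta_x]-\nu[\eta_x])^2}{\nu[\eta_x]} .
$$
By (2.1), $\nu[\eta_x]\ge e^{-2B}\delta_0/2$. By (1.1) with $G=\langle v,\eta-\nu[\eta]\rangle$ and $v=(\nu[f\eta]-\nu[\eta])/K$,
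$$
|\nu[f\eta]-\nu[\eta]|^2\le2K\operatorname{Ent}_\nu f .
$$
So the loss is at most $(C_3/n)\operatorname{Ent}_\nu f$, and by homogeneity this holds for every $f\ge0$. There are fewer than $n$ steps. For $n\ge2C_3$, the final revealed set $S$ therefore satisfies
$$
\operatorname{Ent}_{\mu_N}f\le e^{2C_3}\,\mathbb E\operatorname{Ent}_{\mu_N(\cdot\mid S\subset\eta)}f .
$$

The final measure has $k_0$ particles on $m\ge n/2$ sites, and $k_0\le\delta_1m$. Moreover,
$$
\log(m/k_0)\le\max\{\log(n/N),\log(2/\delta_0)\}\le C\log(n/N).
$$
Applying Proposition 3.5 and averaging over $S$ proves (2.3). ∎

### 3.4. From spectral independence to concentration

The next lemma is a simple form of the passage from spectral independence to entropy estimates; compare [CLV21, AJKPV22].

**Lemma 3.7.** *A $\chi$-spectrally independent measure $\nu$ is $(\chi^2/4)$-subgaussian.*

*Proof.* We use induction on the number of non-constant coordinates, and ignore the constant ones. Put $D_x=\operatorname{Var}_\nu\eta_x$ and
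$$
\Psi(x,y)=\operatorname{Cov}_\nu(\eta_x,\eta_y)/D_x=\nu[\eta_y\mid\eta_x=1]-\nu[\eta_y\mid\eta_x=0].
$$
The matrix $\Psi$ is self-adjoint and nonnegative in $\ell^2(D)$, with norm at most $\chi$. Given $v$, there is therefore a site $x$ with $|(\Psi v)_x|\le\chi|v_x|$. For this site,
$$
\nu[\langle v,\eta\rangle\mid\eta_x]-\nu[\langle v,\eta\rangle]=(\eta_x-\nu[\eta_x])(\Psi v)_x .
$$
By Hoeffding's lemma, the exponential of this variable has mean at most $e^{\chi^2v_x^2/8}$. The induction hypothesis, applied conditionally on $\eta_x$, contributes a factor of at most $e^{\chi^2(|v|^2-v_x^2)/8}$. Multiplying the two bounds gives the result. ∎

*Proof of Theorem 2.4.* Under (b), the result follows from Lemma 3.7 and Theorem 3.6. Assume (a), and allow constants to depend on $\chi$. Fix $S$ with $k:=N-|S|\ge\delta_0n$. We must show that $\nu=\mu_N(\,\cdot\mid S\subset\eta)$ is $K$-subgaussian with $K=K(b,\Delta,\chi)$.

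We regard $\nu$ as a measure on the $m=n-|S|$ free sites, so that $\delta_0\le k/m\le1/2$. Hoeffding's lemma gives $K\le m/4$, so we may assume that $m$ is large.

Choose $z$ so that $\mu=\mu^z(\,\cdot\mid S\subset\eta)$ has on average $k$ particles on the free sites. Then $\nu=\mu(\,\cdot\mid|\eta|=k)$. Under $\mu$, the log-odds of a site being occupied, given all the others, lie in $[z-B,z+B]$. Since the mean density is $k/m$, we have $|z|\le B+\log(1/\delta_0)$. All single-site conditional probabilities therefore lie in $[\varepsilon,1-\varepsilon]$, for a constant $\varepsilon>0$.

A greedy choice gives at least $m/\Delta^2$ free sites, no two of which interact. Split them into two sets $I_1,I_2$, each of size at least $m/(3\Delta^2)$. Given the configuration outside $I_j$, the number $|\eta|$ is an integer plus a sum of independent Bernoulli variables. Its conditional variance $\sigma^2$ lies between $m/C$ and $m/4$.

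For any such sum $X$, with mean $\xi$, the local limit theorem (see [Pit97]) states that
$$
\sup_{l\in\mathbb Z}\Big|\sigma\,\mathbb P(X=l)-\frac1{\sqrt{2\pi}}e^{-(l-\xi)^2/(2\sigma^2)}\Big|\le\frac{C_0}{\sigma},
$$
with $C_0$ universal. In particular,
$$
\mu\big(|\eta|=k\mid\eta\setminus I_j\big)\le C/\sqrt m .
$$
Spectral independence gives $\operatorname{Var}_\mu|\eta|\le\chi m/4$. So, with probability at least $3/4$, the conditional mean $\xi$ lies within $\sqrt{\chi m}$ of $k$. For large $m$, the local limit theorem then also gives
$$
\mu(|\eta|=k)\ge1/(C\sqrt m).
$$
Dividing the two estimates, we conclude that
$$
\nu[g]\le C\mu[g]\quad\text{for every }g\ge0\text{ that does not depend on the sites in }I_j. \tag{3.6}
$$

Write $v=v'+v''$, where $v'$ is the restriction of $v$ to $I_1$. Then $v'$ vanishes on $I_2$, and $v''$ vanishes on $I_1$. The Cauchy–Schwarz inequality, (3.6) and Lemma 3.7 for $\mu$ give
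$$
\nu\big[e^{\langle v,\eta-\mu[\eta]\rangle}\big]\le C\,\mu\big[e^{2\langle v',\eta-\mu[\eta]\rangle}\big]^{1/2}\mu\big[e^{2\langle v'',\eta-\mu[\eta]\rangle}\big]^{1/2}\le Ce^{\chi^2|v|^2/4}.
$$
Thus, for unit vectors $v$, the variables $\langle v,\eta-\mu[\eta]\rangle$ have uniformly Gaussian tails under $\nu$. After centring at their $\nu$-means, they satisfy the subgaussian bound with a constant $K$ [Ver18, Proposition 2.5.2 and Lemma 2.6.8]. Theorem 3.6 completes the proof. ∎

## 4. Examples

Let $\Gamma$ be a graph on $V$ with degrees at most $d$, and put $\sigma_x=2\eta_x-1$. The Ising potential
$$
H(\eta)=\sum_{xy\in\Gamma}J_{xy}\sigma_x\sigma_y+\sum_xh_x\sigma_x,\qquad |J_{xy}|,\,|h_x|\le b,
$$
belongs to $\mathcal G(b,d+1)$. Fixing $N$ amounts to fixing the magnetization. The conductances remain arbitrary, and the usual Kawasaki dynamics corresponds to $c_{xy}=\mathbf 1\{xy\in\Gamma\}$. To verify spectral independence, it suffices to bound $\max_x\sum_y|\Psi(x,y)|$ for all pinnings, with $\Psi$ as in Lemma 3.7.

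### 4.1. Ferromagnetic models

Let $\langle\cdot\rangle_0$ denote the grand canonical expectation with the same couplings and no field. The susceptibility is $\chi_0=\max_x\sum_y\langle\sigma_x\sigma_y\rangle_0$.

**Theorem 4.1.** *If $J_{xy}\ge0$, the conclusions of Theorem 2.4 hold for all $1\le N\le n/2$, with $C=C(b,d,\chi_0)$.*

**Remark 4.2.** Suppose that $\Gamma$ is a subgraph of $\mathbb Z^D$ and $0\le J_{xy}\le\beta<\beta_c(D)$. Then $\chi_0$ is bounded, by Griffiths' inequality and [ABF87]. So throughout the high-temperature phase, the Kawasaki gap is comparable to the random walk gap on every finite connected subgraph, however irregular. Arbitrary boundary conditions are included, since they act as bounded fields.

*Proof of Theorem 4.1.* Ding, Song and Sun [DSS23, Theorem 1.1] proved that, for any external field, with infinite values allowed,
$$
\langle\sigma_y\mid\sigma_x=1\rangle-\langle\sigma_y\mid\sigma_x=-1\rangle\le2\langle\sigma_x\sigma_y\rangle_0 .
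$$
The left-hand side equals $2\Psi(x,y)$, and it is nonnegative by the FKG inequality. Chemical potentials and pinnings are external fields. Hence (a) holds with $\chi=\chi_0$. ∎

### 4.2. The tree uniqueness regime

**Theorem 4.3.** *Let $J_{xy}\equiv J$, of either sign, with $(d-1)\tanh|J|<1$. Then the conclusions of Theorem 2.4 hold for all $1\le N\le n/2$, with $C=C(b,d,J)$.*

For exchanges between arbitrary pairs, (iii) gives mixing after $O(n\log n)$ attempted exchanges, uniformly in the magnetization.

*Proof.* By [CLV23], $\Psi(x,y)$ is the sum of the influences of the root on the copies of $y$ in the tree of self-avoiding walks from $x$. On a tree, influences multiply along paths. The influence across one edge is at most $\tanh|J|$ in absolute value, whatever the fields. Hence (a) holds with
$$
\chi=1+\sum_{l\ge1}d(d-1)^{l-1}\tanh^l|J|.\qquad ∎
$$

### 4.3. Random regular graphs

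The criterion of Theorem 3.6 involves only canonical measures. It can therefore apply when the grand canonical measure has a phase transition.

**Theorem 4.4.** *Fix $d\ge3$ and $|J|<1/(8\sqrt{d-1})$, and let $\Gamma$ be a uniformly random $d$-regular graph on $n$ vertices. With probability tending to one, the nearest-neighbour Kawasaki dynamics with coupling $J$ and no field has the following properties for all $1\le N\le n/2$. Its spectral gap lies between $1/C$ and $C$, and*
$$
\operatorname{Ent}_{\mu_N}(f^2)\le C\log(n/N)\,\mathcal E(f,f),\qquad C=C(d,J).
$$
*At fixed density, its mixing time is $O(\log n)$.*

For large $d$, this range extends beyond the uniqueness threshold. It is the range treated in [BBD25], and the theorem removes the polylogarithmic losses in their bounds. The covariance estimate below comes from that work.

*Proof.* By Friedman's theorem [Fri08], the adjacency matrix $\mathsf A$ has its nontrivial eigenvalues in $[-2\sqrt{d-1}-o(1),\,2\sqrt{d-1}+o(1)]$. In particular, $\lambda$ is of order one. Moreover, on the orthogonal complement of the constants, the spectrum of $4J\mathsf A$ lies in an interval of fixed length $\theta<2$.

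Both $\sum_x\eta_x$ and $\sum_x\eta_x^2$ are constant when $|\eta|=N$. We can therefore write
$$
H(\eta)=\tfrac12\langle\eta,M\eta\rangle+\text{const}\quad\text{on }\{|\eta|=N\},\qquad 0\le M\le\theta .
$$
Fix $S$, and let $\psi(h)=\log\sum e^{\langle h,\eta\rangle}$, where the sum is over $\eta\supset S$ with $|\eta|=N$. A product measure conditioned on its sum has nonpositive pair correlations, and the rows of its covariance matrix sum to zero. Hence $\operatorname{Hess}\psi\le1/2$.

Put $K=1/(2-\theta)$. Since $|h+M^{1/2}g|^2\le2(K|h|^2+|g|^2)$, the function
$$
(h,g)\mapsto\psi(h+M^{1/2}g)-\tfrac12|g|^2-\tfrac K2|h|^2
$$
is concave. Integrating its exponential over $g\in\mathbb R^V$ and applying Prékopa's theorem, we find that
$$
h\mapsto\log\mu_N\big[e^{\langle h,\eta\rangle}\mid S\subset\eta\big]-\tfrac K2|h|^2
$$
is concave. Thus $\mu_N(\,\cdot\mid S\subset\eta)$ is $K$-subgaussian, and Theorem 3.6 applies. The mixing time bound follows as in Remark 2.5. ∎

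## Appendix: Two lemmas on networks

The first lemma is the usual network reduction, as in [CLR10], together with an inequality on subsets.

**Lemma A.1.** *Let $c$ be connected conductances on $V$ with gap $\lambda$, and let $|V\setminus S|\ge2$. There are conductances $c^S$ on $V\setminus S$, with gap at least $\lambda$, such that for all $S\subset\zeta\subset V$ and $g:\zeta\to\mathbb R$,*
$$
\sum_{xy\subset\zeta\setminus S}c^S_{xy}(g(x)-g(y))^2\le\sum_{xy\subset\zeta}c_{xy}(g(x)-g(y))^2 .
$$

*Proof.* By induction it suffices to treat $S=\{u\}$. Put $c_u=\sum_{x\ne u}c_{ux}$ and $c^S_{xy}=c_{xy}+c_{ux}c_{uy}/c_u$. A weighted variance is at most the mean square deviation from $g(u)$, so
$$
\sum_{xy\subset\zeta\setminus\{u\}}c_{ux}c_{uy}(g(x)-g(y))^2\le c_u\sum_{x\in\zeta\setminus\{u\}}c_{ux}(g(x)-g(u))^2 .
$$
This proves the inequality. Equality holds if $\zeta=V$ and $g(u)=\sum_xc_{ux}g(x)/c_u$. Extending a function on $V\setminus\{u\}$ in this way shows that the gap does not decrease. ∎

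The second lemma is the exclusion case of a comparison proposed by Hermon and Salez [HS21]. Related comparisons appear in [HKS26, Alo26], and we claim no novelty for it. The doubling step in the proof is due to Alon and Kozma [AK20].

**Lemma A.2.** *Let $c$ be conductances with gap $\lambda>0$ on a set $F$ of $m\ge2$ sites. Let $\pi$ be uniform on the subsets of $F$ of a given size, and put $D(x,y)=\pi[(\nabla_{xy}f)^2]$, with $D(x,x)=0$. Then*
$$
\frac\lambda m\sum_{xy}D(x,y)\le5\sum_{xy}c_{xy}D(x,y).
$$

*Proof.* For a symmetric stochastic matrix $P$, let $D(P)=\sum_{x,y}P(x,y)D(x,y)$, summed over ordered pairs. The octopus inequality [CLR10, Theorem 2.3] states that, for $u\in F$ and weights $a_x\ge0$ on $F\setminus\{u\}$,
$$
\sum_{xy\subset F\setminus\{u\}}a_xa_yD(x,y)\le\Big(\sum_xa_x\Big)\sum_xa_xD(u,x).
$$
Take $a_x=P(u,x)$, add the terms in which $x$ or $y$ equals $u$, and sum over $u$. This gives $D(P^2)\le2D(P)$. For the heat kernel $P_t$ of the free particle, it follows that
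$$
D(P_t)\le\lim_{j\to\infty}2^jD(P_{t/2^j})=2t\sum_{xy}c_{xy}D(x,y). \tag{A.1}
$$

Fix $u$ and put $f_x=\nabla_{xu}f$, with $f_u=0$. Then
$$
\pi[f_xf_y]=\tfrac14\big(D(x,u)+D(y,u)-D(x,y)\big)+\tfrac12\mathbf 1\{x=y\}D(x,u). \tag{A.2}
$$
This is immediate if two of $x,y,u$ coincide. Otherwise, condition on the configuration outside these three sites. Only the cases of one particle or one hole among them contribute. In these cases (A.2) reduces to the identity $2\alpha\beta=\alpha^2+\beta^2-(\alpha-\beta)^2$.

Let $\Pi$ be the matrix with all entries $1/m$, and take $t=(\log8)/\lambda$. The matrix $P_t-\Pi$ is positive semidefinite, has zero row sums, and has norm at most $1/8$. Pairing it with (A.2) and dropping the nonnegative diagonal term gives
$$
\tfrac14\big(D(\Pi)-D(P_t)\big)\le\sum_{x,y}(P_t-\Pi)(x,y)\,\pi[f_xf_y]\le\tfrac18\sum_xD(x,u).
$$
The average of the last sum over $u$ is $D(\Pi)$. Hence $D(\Pi)\le2D(P_t)$. The result follows from (A.1), since $D(\Pi)=\frac2m\sum_{xy}D(x,y)$ and $2\log8<5$. ∎

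## References

[ABF87] M. Aizenman, D. Barsky and R. Fernández. The phase transition in a general class of Ising-type models is sharp. *J. Stat. Phys.* 47 (1987).

[AJKPV22] N. Anari, V. Jain, F. Koehler, H. T. Pham and T.-D. Vuong. Entropic independence: optimal mixing of down-up random walks. *STOC* 2022.

[AK20] G. Alon and G. Kozma. Comparing with octopi. *Ann. Inst. Henri Poincaré Probab. Stat.* 56 (2020).

[Alo26] G. Alon. Spectral comparison on Specht modules and mixing of the interchange process. arXiv:2610.22151.

[ALO20] N. Anari, K. Liu and S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. *FOCS* 2020.

[BBD25] R. Bauerschmidt, T. Bodineau and B. Dagallier. Kawasaki dynamics beyond the uniqueness threshold. *Probab. Theory Related Fields* (2025).

[BCDP06] A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. *J. Funct. Anal.* 232 (2006).

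[CDP09] P. Caputo, P. Dai Pra and G. Posta. Convex entropy decay via the Bochner–Bakry–Emery approach. *Ann. Inst. Henri Poincaré Probab. Stat.* 45 (2009).

[CE22] Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. *FOCS* 2022.

[CLR10] P. Caputo, T. Liggett and T. Richthammer. Proof of Aldous' spectral gap conjecture. *J. Amer. Math. Soc.* 23 (2010).

[CLV21] Z. Chen, K. Liu and E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. *STOC* 2021.

[CLV23] Z. Chen, K. Liu and E. Vigoda. Rapid mixing of Glauber dynamics up to uniqueness via contraction. *SIAM J. Comput.* 52 (2023).

[CMR02] N. Cancrini, F. Martinelli and C. Roberto. The logarithmic Sobolev constant of Kawasaki dynamics under a mixing condition revisited. *Ann. Inst. Henri Poincaré Probab. Stat.* 38 (2002).

[DSS23] J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. *Probab. Theory Related Fields* 186 (2023).

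[EM12] M. Erbar and J. Maas. Ricci curvature of finite Markov chains via convexity of the entropy. *Arch. Ration. Mech. Anal.* 206 (2012).

[EMT15] M. Erbar, J. Maas and P. Tetali. Discrete Ricci curvature bounds for Bernoulli–Laplace and random transposition models. *Ann. Fac. Sci. Toulouse* 24 (2015).

[FM16] M. Fathi and J. Maas. Entropic Ricci curvature bounds for discrete interacting systems. *Ann. Appl. Probab.* 26 (2016).

[Fri08] J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. *Mem. Amer. Math. Soc.* 195 (2008).

[HKS26] J. Hermon, G. Kozma and J. Salez. Universality of cutoff for the exclusion process. arXiv:2609.31187.

[HS21] J. Hermon and J. Salez. The interchange process on high-dimensional products. *Ann. Appl. Probab.* 31 (2021).

[JMPV23] V. Jain, M. Michelen, H. T. Pham and T.-D. Vuong. Optimal mixing of the down-up walk on independent sets of a given size. *FOCS* 2023.

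[KPPY24] A. Kuchukova, M. Pappik, W. Perkins and C. Yap. Fast and slow mixing of the Kawasaki dynamics on bounded-degree graphs. *RANDOM* 2024.

[LeY98] T.-Y. Lee and H.-T. Yau. Logarithmic Sobolev inequality for some models of random walks. *Ann. Probab.* 26 (1998).

[LP17] D. Levin and Y. Peres. *Markov Chains and Mixing Times*, 2nd ed. Amer. Math. Soc., 2017.

[LuY93] S. L. Lu and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. *Comm. Math. Phys.* 156 (1993).

[Pit97] J. Pitman. Probabilistic bounds on the coefficients of polynomials with only real zeros. *J. Combin. Theory Ser. A* 77 (1997).

[Ver18] R. Vershynin. *High-Dimensional Probability*. Cambridge Univ. Press, 2018.

[Yau96] H.-T. Yau. Logarithmic Sobolev inequality for lattice gases with mixing conditions. *Comm. Math. Phys.* 181 (1996).
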